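\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand\norm[1]{\left\lVert #1\right\rVert}
\newcommand\abs[1]{\left\lvert #1\right\rvert}
\newcommand\inprod[2]{\left\langle #1,#2\right\rangle}
\newcommand\hsnorm[1]{\norm{#1}_{\mathrm{HS}}}
\newcommand\snorm[1]{\norm{#1}_{\mathrm{S}}}
\newcommand\IC{\mathbb{C}}
\newcommand\IR{\mathbb{R}}
\newcommand\IQ{\mathbb{Q}}
\newcommand\IZ{\mathbb{Z}}
\newcommand\IN{\mathbb{N}}
\newcommand\FG{\mathbb{F}}
\newcommand\cS{\mathcal{S}}
\newcommand\cD{\mathcal{D}}
\newcommand\cW{\mathcal{W}}
\DeclareMathOperator{\Lg}{L}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\dec}{dec}
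\DeclareMathOperator{\Stab}{Stab}

\begin{document}
\title[Weak amenability of amalgamated free products]{Weak amenability of amalgamated free products over infinite subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a group acting on a tree, for instance an amalgamated free product or an HNN extension, and suppose that the Cowling--Haagerup constants of the vertex stabilizers are bounded. We show that $G$ is weakly amenable if and only if it has a weakly amenable quotient into which the edge stabilizers inject. The edge stabilizers may be infinite and non-amenable, and the tree need not be locally finite. The proof gives the exact constant in many cases: the double of a group along an arbitrary subgroup has the same constant as the group, and the constant of a free product is the maximum of the constants of the factors. As an application we prove a Higman embedding theorem for weak amenability: every recursively presented group embeds into a finitely presented group with the same Cowling--Haagerup constant.
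\end{abstract}

\maketitle

\section*{Introduction}
Let $G$ be a discrete group. The Herz--Schur norm $\hsnorm{\varphi}$ of a function $\varphi$ on $G$ is the completely bounded norm of the map $u_g\mapsto\varphi(g)u_g$ on the group von Neumann algebra $\Lg G$. Following Cowling and Haagerup \cite{CH}, one calls $G$ weakly amenable if the constant function $1$ is a pointwise limit of finitely supported functions whose Herz--Schur norms are bounded. The infimum of the possible bounds is denoted by $\Lambda(G)$. Haagerup showed that $\Lambda(G)$ is also the constant in the weak$^\ast$ completely bounded approximation property (W$^\ast$CBAP) of $\Lg G$ \cite{H86}.

On free products, approximations of this kind start from radial multipliers. These go back to Haagerup \cite{H79}. They were described by Haagerup, Steenstrup and Szwarc for trees \cite{HSS} and by Wysocza\'nski for free products of groups \cite{W}. Haagerup and M\"oller carried the estimates over to free products of operator algebras \cite{HM}, M\"oller allowed an amalgam of finite index \cite{M}, and Deprez allowed an arbitrary amalgam of finite von Neumann algebras \cite{D}. So one can always cut off the length of a reduced word. To obtain an approximation property one must also cut off its letters, and much less is known about that.

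Bo\.zejko and Picardello treated amenable groups amalgamated over a finite subgroup \cite{BP}. Ricard and Xu showed that free products preserve the condition $\Lambda=1$ \cite{RX}, and Reckwerdt extended this to graph products \cite{R}. Certain relatively hyperbolic groups are treated in \cite{GRT}. Whether a free product of two weakly amenable groups is weakly amenable is recorded as an open problem in \cite[Question 6.15]{V} and in \cite{DG}. Over an infinite subgroup some hypothesis is needed, because $\IZ^2\rtimes\SL_2(\IZ)$ is an amalgamated free product of two amenable groups and is not weakly amenable \cite{H86,O}. The positive results closest to ours concern generalized Baumslag--Solitar groups. Gal and Januszkiewicz \cite{GJ}, for the Haagerup property, and Cornulier and Valette \cite{CV}, also for weak amenability, combine the action on the Bass--Serre tree with a second homomorphism that detects the stabilizers. In their setting the tree is locally finite, and the combined action is proper.

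The present paper shows that a second homomorphism suffices on an arbitrary tree, and that it only has to detect the \emph{edge} stabilizers. We first describe the method.

Consider $G=G_1\ast_HG_2$. One would like to send a reduced word $g_1\cdots g_n$ to a product $\varphi(g_1)\cdots\varphi(g_n)$, where $\varphi$ stands for multipliers on the factors. This meets two difficulties. The letters are only defined up to multiplication by $H$. And when $\hsnorm{\varphi}>1$, it is not clear that the norm of the product stays bounded as $n$ grows.

Suppose that $\theta:G\to K$ is injective on $H$. Then $G$ acts freely on the pairs $(e,k)$ that consist of an edge of the Bass--Serre tree and an element of $K$. So every $k\in K$ selects a representative in each coset of $H$, in an equivariant way. To define the letters of $x^{-1}y$, we walk along the geodesic from $x$ to $y$. At each vertex we use $\theta(x)$ to select the representative of the incoming edge, and $\theta(y)$ to select that of the outgoing edge. We multiply by a radial multiplier and by a finitely supported multiplier on $K$, so that $\theta(x)^{-1}\theta(y)$ stays in a finite set. Once this element is fixed, and a root of the tree is chosen, every letter but one is determined by $x$ alone or by $y$ alone.

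For the second difficulty we replace $\varphi$ by an average of many multipliers with rapidly increasing supports, as in the construction of quasicentral approximate units \cite{A}. Up to a small error, such an average has a factorization in which the part of norm larger than $1$ is weighted by the amount by which the multiplier has already decayed. Along a ray these weights telescope, in the same way as for the positive definite kernel $r^{d(x,y)}$. The constant of the vertex groups is therefore paid only once.

In the statement below, $\Lambda(G_v,\theta)$ is defined like $\Lambda(G_v)$, except that the multipliers need only have finite support on each fibre of $\theta$. It is at most $\Lambda(G_v)$, and it equals $1$ when $\theta$ is injective on $G_v$.

\begin{theorem}[see theorem \ref{thm:main}]\label{thm:main:intro}
Let $G$ act without inversions on a tree, and let $\theta:G\to K$ be a homomorphism whose kernel has finite intersection with every edge stabilizer. Then
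\[\Lambda(G)\leq\Lambda(K)\,\sup_v\Lambda(G_v,\theta)\leq\Lambda(K)\,\sup_v\Lambda(G_v),\]
where $G_v$ runs over the vertex stabilizers.
\end{theorem}

If $G$ is weakly amenable one can take $K=G$. So an amalgamated free product of weakly amenable groups is weakly amenable exactly when the amalgamated subgroup survives in some weakly amenable quotient. The trivial group $K$ gives $\Lambda(G_1\ast G_2)=\max(\Lambda(G_1),\Lambda(G_2))$, and the folding map gives $\Lambda(G\ast_HG)=\Lambda(G)$ for every subgroup $H$. These and other consequences are collected in section \ref{sect:cons}. There we also show that the statement about doubles is false for general von Neumann algebras, even of type I.

Theorem \ref{thm:main:intro} covers enough constructions to carry out a whole proof of Higman's embedding theorem \cite{Hi}.

\begin{theorem}[see theorem \ref{thm:higman}]\label{thm:higman:intro}
Every countable recursively presented group $Q$ embeds into a finitely presented group $G$ with $\Lambda(G)=\Lambda(Q)$. In particular, a finitely generated group is a subgroup of a finitely presented weakly amenable group if and only if it is recursively presented and weakly amenable.
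\end{theorem}

\section{Preliminaries and Notation}
The set $\IN$ contains $0$. We write $[P]$ for the number that is $1$ if the statement $P$ holds and $0$ otherwise. Taking the real part of a multiplier does not increase its norm, so all kernels, multipliers and Hilbert spaces in sections \ref{sect:local} and \ref{sect:main} are real.

\subsection{Schur multipliers}
The Schur norm $\snorm{\kappa}$ of a kernel $\kappa$ on $X\times Y$ is the infimum of the numbers $C$ for which one can write
\[\kappa(x,y)=\inprod{\xi(x)}{\eta(y)}\qquad\text{with }\norm{\xi(x)}^2\leq C\text{ and }\norm{\eta(y)}^2\leq C.\]
We use the following facts without comment. The Schur norm dominates the supremum norm, is submultiplicative for the pointwise product, and does not increase under substitution of maps in the two variables. The norm of a block diagonal kernel is the supremum of the norms of the blocks. In particular a kernel $[f(x)=g(y)]$ has norm at most $1$. For scalar functions $f$ and $g$, the kernel $f(x)g(y)$ has norm $\norm{f}_\infty\norm{g}_\infty$.

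All that we need about radial multipliers is the following well-known lemma.

\begin{lemma}\label{lem:radial}
For $R\in\IN$ and $\varepsilon>0$ there is a finitely supported $\rho:\IN\to[0,1]$ such that $\rho(n)\geq1-\varepsilon$ for $n\leq R$, and such that $\rho(d(x,y))$ has Schur norm at most $1+\varepsilon$ on every tree.
\end{lemma}
\begin{proof}
Attach a ray to the tree, and let $x=x_0,x_1,\ldots$ be the path from $x$ to its end. Then
\[[d(x,y)=n]=\sum_{i+j=n}[x_i=y_j]-\sum_{i+j=n-2}[x_i=y_j],\]
so this kernel has norm at most $2(n+1)$. For $0<s<1$, the kernel $s^{d(x,y)}$ is positive definite \cite{H79,HSS} and hence has norm $1$. Take $\rho(n)=s^n[n\leq N]$, with $s$ close to $1$ and then $N$ large.
\end{proof}

\subsection{Weak amenability}
The norm $\hsnorm{\varphi}$ is the Schur norm of the kernel $\varphi(x^{-1}y)$ \cite{BF}, and it is at most $\norm{\varphi}_1$.

\begin{definition}
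Let $\theta:G\to K$ be a homomorphism. We denote by $\Lambda(G,\theta)$ the infimum of all $C$ with the following property. For every finite $E\subset G$ there is a function $\varphi$ on $G$ with $\hsnorm{\varphi}<C$ that equals $1$ on $E$ and has finite support on each fibre of $\theta$.
\end{definition}

It makes no difference to ask only that $\varphi$ is arbitrarily close to $1$ on $E$, since the error can be corrected by a function of small $\ell^1$-norm. So $\Lambda(G,\theta)=\Lambda(G)$ when $\theta$ is trivial. In general $1\leq\Lambda(G,\theta)\leq\Lambda(G)$. The constant function shows that $\Lambda(G,\theta)=1$ if $\ker\theta$ is finite. If $\theta$ is the projection of $K\times Q$ onto $K$, then multipliers pulled back from $Q$ show that
\begin{equation}\label{eq:product}
\Lambda(K\times Q,\theta)\leq\Lambda(Q).
\end{equation}
The number $\Lambda(G,\theta)$ does not increase when we restrict to a subgroup, and it takes the same value on conjugate subgroups.

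We also use the standard properties of $\Lambda$, see \cite{CH} and \cite[Section 12.3]{BO}. It equals $1$ for amenable groups, it is multiplicative for direct products, and it does not change on passing to a subgroup of finite index. Moreover, $\Lambda(G)$ is the supremum of the constants of the finitely generated subgroups of $G$.

\section{The local kernels}\label{sect:local}
For the whole of this section we fix the following data.
\begin{itemize}
\item An action without inversions of $G$ on a tree $T_0$, with finitely many orbits of vertices and of edges.
\item A homomorphism $\theta:G\to K$ whose kernel meets each edge stabilizer in a finite group.
\item A real number $C>\sup_v\Lambda(G_v,\theta)$. In particular $C>1$.
\item A finite symmetric subset $F\subset K$ that contains $1$.
\end{itemize}

Choose a vertex $v_\ast$ of $T_0$. For every $x\in G$, attach two new leaves $x$ and $x'$ to the vertex $xv_\ast$. The group $G$ acts on the resulting tree $T$, freely on the new leaves. We regard $G$ as a set of leaves of $T$, and we call the vertices of $T_0$ \emph{inner}. The leaf $o=1'$ serves as a root. For an inner vertex $v$, let $e_v$ be the oriented edge that starts at $v$ and points towards $o$.

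\begin{definition}
A \emph{state} at an inner vertex $v$ is a pair $a=(e,k)$, where $e$ is an oriented edge of $T$ that starts at $v$ and $k\in K$. We write $\Omega_v$ for the set of states at $v$, and $\Omega=\bigsqcup_v\Omega_v$. For states $a=(e,k)$ and $b=(e',k')$ we put $\iota(a,b)=[e=e']$. The pair $(a,b)$ is \emph{admissible} if $a$ and $b$ are states at the same vertex and $k^{-1}k'\in F$.
\end{definition}

A \emph{local kernel} is a kernel on $\Omega\times\Omega$ that vanishes outside $\bigsqcup_v\Omega_v\times\Omega_v$. The group $G$ acts on $\Omega$ by $g(e,k)=(ge,\theta(g)k)$. By the assumption on $\theta$, \emph{the stabilizer of every state is finite}.

We call a set of states, or of pairs of states, \emph{small} if it is a finite union of $G$-orbits. We treat sets of pairs as relations: $(a,c)\in ZZ'$ means that $(a,b)\in Z$ and $(b,c)\in Z'$ for some $b$. Since stabilizers are finite, a small relation relates each state to finitely many others. It follows that the composition of two small relations is small. The relation
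\[\cS=\{((e,k),(e,kf))\mid (e,k)\in\Omega,\ f\in F\}\]
is $G$-invariant, reflexive and symmetric, and it relates each state to $\abs{F}$ states. So $Z\cS$ and $\cS Z$ are small whenever $Z$ is small.

\begin{lemma}\label{lem:one}
Let $Y$ be a small set of admissible pairs. There is a $G$-invariant local kernel $\kappa$ with $\snorm{\kappa}<C$ that equals $1$ on $Y$, and such that the admissible pairs with $\kappa\neq\iota$ form a small set.
\end{lemma}
\begin{proof}
Choose a representative in each orbit of inner vertices, and write $w(v)$ for the representative of $Gv$. Put $P_v=\{g\in G\mid gw(v)=v\}$. Then $P_{gv}=gP_v$, and $g^{-1}h\in G_{w(v)}$ for $g,h\in P_v$. In each orbit of states choose a state $a$, say at $v$, and an element $h\in P_v$, and put $\gamma(ga)=g\Stab(a)h$. In this way we assign to every state $a\in\Omega_v$ a finite nonempty set $\gamma(a)\subset P_v$, with $\gamma(ga)=g\gamma(a)$.

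The elements $g^{-1}h$ with $g\in\gamma(a)$, $h\in\gamma(b)$ and $(a,b)\in Y$ form a finite set $E$. For each representative $w$, choose a function $\varphi_w$ on $G_w$ with $\hsnorm{\varphi_w}<C$ that equals $1$ on $E\cap G_w$ and has finite support on each fibre of $\theta$. Let $U$ be the small set of all states that occur in a pair of $Y$. For $a,b\in\Omega_v$ define
\[\kappa(a,b)=\begin{cases}
\displaystyle\frac1{\abs{\gamma(a)}\abs{\gamma(b)}}\sum_{g\in\gamma(a),\,h\in\gamma(b)}\varphi_{w(v)}(g^{-1}h)&\text{if }a,b\in U,\\
\iota(a,b)&\text{if }a,b\notin U,\\
0&\text{otherwise.}
\end{cases}\]
This kernel is invariant and equals $1$ on $Y$. It is block diagonal. Averaging the vectors in a factorization of $\varphi_w$, we see that $\snorm{\kappa}\leq\max(1,\max_w\hsnorm{\varphi_w})<C$.

Let $(a,b)$ be admissible with $\kappa(a,b)\neq\iota(a,b)$. Then one of the two states lies in $U$. The two cases are alike, so suppose that $a\in U$. Since $U$ is small, it suffices to show that for fixed $a=(e,k)\in U\cap\Omega_v$ there are finitely many such $b$. At most $\abs F$ of them satisfy $\iota(a,b)=1$. For the others we have $\kappa(a,b)\neq0$, so $b\in U$. Write $b=sb_0$, with $s\in G$ and with $b_0=(e_0,k_0)$ in a finite set of representatives for $U$. Admissibility gives $\theta(s)\in kFk_0^{-1}$. Moreover, $\varphi_{w(v)}(g^{-1}sh)\neq0$ for some $g\in\gamma(a)$ and $h\in\gamma(b_0)$. Thus $g^{-1}sh$ lies in the support of $\varphi_{w(v)}$ and in one of finitely many fibres of $\theta$. This leaves finitely many possibilities for $s$.
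\end{proof}

We now average the kernels of lemma \ref{lem:one}. In the next proposition only $\kappa$ is invariant. The other objects depend on the root.

\begin{proposition}\label{prop:local}
Let $Y$ be a small set of admissible pairs and let $\delta>0$. There are a kernel $\kappa$ with all the properties in lemma \ref{lem:one}, a function $p:\Omega\to[0,1]$, maps $\alpha,\beta$ from $\Omega$ to a Hilbert space, and a local kernel $\zeta$ with $\snorm{\zeta}\leq\delta$, such that the following hold.
\begin{enumerate}
\item For every state $a$, both $\norm{\alpha(a)}^2$ and $\norm{\beta(a)}^2$ are at most $C(1-p(a)^2)$.
\item Put $\kappa^\circ(a,b)=p(a)p(b)+\inprod{\alpha(a)}{\beta(b)}$. Then $\kappa=\kappa^\circ+\zeta$ on admissible pairs.
\item If $(a,b)\in\cS$, then $\abs{\kappa^\circ(a,b)-1}\leq2\delta$.
\item Let $(a,c)$ be an admissible pair at $v$, where the edge of $c$ is $e_v$ and the edge of $a$ is not. Then $\kappa(a,c)$ and $\kappa(c,a)$ are within $\delta$ of $p(a)$.
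\end{enumerate}
\end{proposition}
\begin{proof}
Choose $n$ with $2C/\sqrt n\leq\delta$.

\textbf{step 1:} We construct kernels $\kappa_1,\ldots,\kappa_n$ and small symmetric relations $Z_0\subset\ldots\subset Z_n$. Let $Z_0=Y\cup Y^{-1}$. Given $Z_{m-1}$, lemma \ref{lem:one} provides a kernel $\kappa_m$ such that
\begin{equation}\label{eq:one}
\kappa_m=1\text{ on all admissible pairs in }\cS Z_{m-1}\cS\,\cup\,Z_{m-1}\cS Z_{m-1}.
\end{equation}
Let $X_m$ be the small symmetric set of admissible pairs $(a,b)$ for which $\kappa_m(a,b)$ or $\kappa_m(b,a)$ differs from $\iota(a,b)$. Choose a small symmetric relation
\begin{equation}\label{eq:Z}
Z_m\supset X_m\cS\,\cup\,(X_m\cup\cS)Z_{m-1}\cS.
\end{equation}
As $\cS$ is reflexive, $Z_m$ contains $X_m$ and $Z_{m-1}$. The average $\kappa=\frac1n\sum_{m=1}^n\kappa_m$ has the properties in lemma \ref{lem:one}.

\textbf{step 2:} For $a=(e,k)\in\Omega_v$, write $a^+=(e_v,k)$. The \emph{level} $\ell(a)$ is the least $m\in\{0,\ldots,n\}$ with $(a,a^+)\in Z_m$, and it is $n+1$ if there is no such $m$. We claim that for an admissible pair $(a,b)$ and $1\leq m\leq n$,
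\begin{align}
\kappa_m(a,b)&=1&&\text{if }\ell(a)<m\text{ and }\ell(b)<m,\label{eq:both}\\
\kappa_m(a,b)&=\kappa_m(b,a)=0&&\text{if }\ell(a)<m<\ell(b).\label{eq:mixed}
\end{align}
Observe that $(a^+,b^+)\in\cS$. In the first case we get $(a,b)\in Z_{m-1}\cS Z_{m-1}$, and (\ref{eq:one}) applies. In the second case, suppose that one of the two values is nonzero. Then $(b,a)\in X_m\cup\cS$. Since $(a,a^+)\in Z_{m-1}$, it follows from (\ref{eq:Z}) that $(b,b^+)\in Z_m$. This contradicts $\ell(b)>m$.

\textbf{step 3:} Write $\kappa_m(a,b)=\inprod{\xi_m(a)}{\eta_m(b)}$, with vectors of squared norm at most $C$. Define
\begin{align*}
p(a)&=\frac1n\sum_{m=1}^n[\ell(a)<m],&
u(a)&=\frac1{\sqrt n}\bigl([\ell(a)<m]-p(a)\bigr)_{m=1}^n\in\IR^n,\\
\alpha(a)&=u(a)\oplus\frac1{\sqrt n}\bigoplus_{m=1}^n[\ell(a)>m]\,\xi_m(a),&
\beta(a)&=u(a)\oplus\frac1{\sqrt n}\bigoplus_{m=1}^n[\ell(a)>m]\,\eta_m(a).
\end{align*}
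With $p=p(a)$, the squared norms of $\alpha(a)$ and $\beta(a)$ are at most
\[p(1-p)+C(1-p)\leq C(1-p^2).\]
This proves (1). We also have
\[\kappa^\circ(a,b)=\frac1n\sum_{m=1}^n\Bigl([\ell(a)<m][\ell(b)<m]+[\ell(a)>m][\ell(b)>m]\,\kappa_m(a,b)\Bigr).\]
Let $(a,b)$ be admissible. By (\ref{eq:both}) and (\ref{eq:mixed}), the $m$-th term equals $\kappa_m(a,b)$ if $m\notin\{\ell(a),\ell(b)\}$, and it vanishes otherwise. So (2) holds with
\[\zeta(a,b)=\frac1n\sum_{m=1}^n[\ell(a)=m]\,\kappa_m(a,b)+\frac1n\sum_{m=1}^n[\ell(a)\neq m][\ell(b)=m]\,\kappa_m(a,b).\]
The first sum is the inner product of $\bigoplus_m[\ell(a)=m]\xi_m(a)$, of norm at most $\sqrt C$, with $\bigoplus_m\eta_m(b)$, of norm at most $\sqrt{nC}$. The second sum is treated in the same way, with the roles of $a$ and $b$ exchanged. Hence $\snorm{\zeta}\leq2C/\sqrt n\leq\delta$.

\textbf{step 4:} Let $(a,b)\in\cS$. If $\kappa_m(a,b)\neq1$, then $(a,b)\in X_m\subset Z_m$, and (\ref{eq:one}) gives $\kappa_{m'}(a,b)=1$ for all $m'>m$. So this happens for at most one $m$, and $\abs{\kappa(a,b)-1}\leq(C+1)/n\leq\delta$. Together with (2), this proves (3).

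Finally, let $(a,c)$ be as in (4). Then $(a^+,c)\in\cS$ and $\iota(a,c)=0$. For $m>\ell(a)$, we get $\kappa_m(a,c)=\kappa_m(c,a)=1$ from (\ref{eq:one}). For $m<\ell(a)$ both values are $0$, because otherwise $(a,a^+)\in X_m\cS\subset Z_m$. The remaining value $m=\ell(a)$ contributes at most $C/n\leq\delta$ to the average.
\end{proof}

\section{Proof of the Main Result}\label{sect:main}

\begin{theorem}[see theorem \ref{thm:main:intro}]\label{thm:main}
Let $G$ act without inversions on a tree, and let $\theta:G\to K$ be a homomorphism such that $G_e\cap\ker\theta$ is finite for every edge $e$. Then
\[\Lambda(G)\leq\Lambda(K)\,\sup_v\Lambda(G_v,\theta).\]
\end{theorem}

We compare two kernels on $G\times G$. The first is invariant, and the second has Schur norm at most $C$. For the next three lemmas we keep the notation of section \ref{sect:local}. We fix $0<r<1$ and $0<\delta\leq1$, together with the objects given by proposition \ref{prop:local}.

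Let $x\neq y$ be elements of $G$, and let $x=v_0,v_1,\ldots,v_d=y$ be the geodesic between these leaves of $T$. Write $v\to w$ for the oriented edge from $v$ to $w$. Define
\begin{equation}\label{eq:Phi}
\Phi(x,y)=\prod_{s=1}^{d-1}r\,\kappa\bigl((v_s\to v_{s-1},\theta(x)),\,(v_s\to v_{s+1},\theta(y))\bigr),
\end{equation}
and put $\Phi(x,x)=1$. Since $\kappa$ is invariant, $\Phi(gx,gy)=\Phi(x,y)$ for all $g\in G$.

\begin{lemma}\label{lem:finite}
For every $N$, only finitely many $y\in G$ satisfy $d(1,y)\leq N$, $\theta(y)\in F$ and $\Phi(1,y)\neq0$.
\end{lemma}
\begin{proof}
Let $y\neq1$ be such an element. All pairs in (\ref{eq:Phi}) are admissible and satisfy $\kappa\neq0=\iota$, so they belong to one small relation. Therefore the edge $v_s\to v_{s-1}$ leaves finitely many possibilities for $v_{s+1}$. The first edge of the geodesic does not depend on $y$, and the lemma follows by induction on $s$.
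\end{proof}

For $x\in G$, let $x=x_0,x_1,\ldots,x_{h(x)}=o$ be the geodesic to the root. For $1\leq i<h(x)$ the vertex $x_i$ is inner, and we put $a_i(x)=(x_i\to x_{i-1},\theta(x))$. For $1\leq i\leq h(x)$ we put
\[A_i(x)=\prod_{1\leq l<i}r\,p(a_l(x)).\]
For a state $a=(e,k)$, let
\[\alpha_r(a)=\sqrt r\,\alpha(a)\oplus\sqrt{r-r^2}\,p(a)\oplus\sqrt{1-r}\,\mathbf 1_e,\]
where $\mathbf 1_e$ is the basis vector in the $\ell^2$-space of the oriented edges. Define $\beta_r$ in the same way from $\beta$. Then
\begin{equation}\label{eq:damped}
\inprod{\alpha_r(a)}{\beta_r(b)}=r\kappa^\circ(a,b)+(1-r)\iota(a,b)-r^2p(a)p(b).
\end{equation}
Now set
\[\xi(x)=A_{h(x)}(x)\oplus\sum_{1\leq i<h(x)}A_i(x)\,\mathbf 1_{x_i}\otimes\alpha_r(a_i(x)),\]
define $\eta(x)$ in the same way from $\beta_r$, and put $\Phi_0(x,y)=\inprod{\xi(x)}{\eta(y)}$.

\begin{lemma}\label{lem:norm}
We have $\snorm{\Phi_0}\leq C$.
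\end{lemma}
\begin{proof}
With $p=p(a)$, proposition \ref{prop:local}(1) gives
\[\norm{\alpha_r(a)}^2\leq rC(1-p^2)+(r-r^2)p^2+(1-r)\leq C(1-r^2p^2).\]
Since $A_1(x)=1$, it follows that
\[\norm{\xi(x)}^2\leq A_{h(x)}(x)^2+C\sum_{1\leq i<h(x)}\bigl(A_i(x)^2-A_{i+1}(x)^2\bigr)\leq C.\]
The same estimate holds for $\eta(x)$.
\end{proof}

For $i,j\geq1$ and $f\in F$, let $\cD_{i,j,f}$ be the set of pairs $(x,y)\in G\times G$ with
\[i<h(x),\quad j<h(y),\quad x_i=y_j,\quad x_{i-1}\neq y_{j-1},\quad\theta(y)=\theta(x)f.\]
On this set $d(x,y)=i+j$. Because $o$ is a leaf that does not belong to $G$, the paths to $o$ from two different elements of $G$ first meet in an inner vertex. So the sets $\cD_{i,j,f}$ and the diagonal form a partition of $\{(x,y)\mid\theta(x^{-1}y)\in F\}$.

\begin{lemma}\label{lem:compare}
Let $\cD$ be the diagonal or one of the sets $\cD_{i,j,f}$. Then $\snorm{1_\cD\cdot(\Phi-\Phi_0)}\leq L\delta$, where $L$ depends only on $C$, $r$, $i$ and $j$.
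\end{lemma}
\begin{proof}
First let $\cD=\cD_{i,j,f}$. We only have to consider the rows with $i<h(x)$ and the columns with $j<h(y)$. There
\[1_\cD(x,y)=[\theta(x)f=\theta(y)]\,\bigl([x_i=y_j]-[x_{i-1}=y_{j-1}]\bigr),\]
so $\snorm{1_\cD}\leq2$.

For $(x,y)\in\cD$, formula (\ref{eq:Phi}) reads
\begin{equation}\label{eq:PhiD}
\Phi(x,y)=B(x)\,B'(y)\,r\kappa(a_i(x),a_j(y)),
\end{equation}
where
\[B(x)=\prod_{1\leq l<i}r\kappa\bigl(a_l(x),(e_{x_l},\theta(x)f)\bigr),\qquad
B'(y)=\prod_{1\leq l<j}r\kappa\bigl((e_{y_l},\theta(y)f^{-1}),a_l(y)\bigr).\]
The function $B$ depends on $x$ alone and $B'$ on $y$ alone. By proposition \ref{prop:local}(4),
\[\norm{B-A_i}_\infty\leq(1+\delta)^i-1\leq2^i\delta,\qquad\norm{B'-A_j}_\infty\leq2^j\delta.\]

Next we compute $\Phi_0$ on $\cD$. Put $m=h(x)-i=h(y)-j$ and $W_t=A_{i+t}(x)A_{j+t}(y)$ for $0\leq t\leq m$. For $0\leq t<m$ put
\[a^t=a_{i+t}(x),\qquad b^t=a_{j+t}(y),\qquad c_t=r\kappa^\circ(a^t,b^t)+(1-r)\iota(a^t,b^t).\]
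By (\ref{eq:damped}),
\begin{equation}\label{eq:telescope}
\Phi_0(x,y)=W_m+\sum_{0\leq t<m}(W_tc_t-W_{t+1})=W_0c_0+\sum_{1\leq t<m}W_t(c_t-1).
\end{equation}
The states $a^0$ and $b^0$ have different edges, so $c_0=r\kappa^\circ(a^0,b^0)$. For $t\geq1$, the state $b^t$ consists of the edge of $a^t$ and the element $\theta(x)f$. Thus $b^t$ is a function of $x$ alone, and $\abs{c_t-1}\leq2\delta$ by proposition \ref{prop:local}(3). The last sum in (\ref{eq:telescope}) is therefore equal to $R(x)A_{j+1}(y)$, where
\[R(x)=\sum_{1\leq t<m}(c_t-1)\,A_{i+t}(x)\prod_{1\leq s<t}r\,p(b^s).\]
As $A_{i+t}(x)\leq r^t$, we have $\norm{R}_\infty\leq2\delta/(1-r)$.

Subtract (\ref{eq:telescope}) from (\ref{eq:PhiD}) and use proposition \ref{prop:local}(2). We find that on $\cD$,
\begin{align*}
\Phi(x,y)-\Phi_0(x,y)={}&\bigl(B(x)B'(y)-A_i(x)A_j(y)\bigr)\,r\kappa(a_i(x),a_j(y))\\
&+A_i(x)A_j(y)\,r\zeta(a_i(x),a_j(y))-R(x)A_{j+1}(y).
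\end{align*}
The right hand side is defined on all rows and columns under consideration. Since $\snorm\kappa\leq C$, $\snorm\zeta\leq\delta$ and $0\leq A_l\leq1$, each of its three terms has Schur norm at most a constant times $\delta$, with a constant that depends only on $C,r,i,j$.

On the diagonal, the same telescoping gives
\[\Phi_0(x,x)=1+\sum_{1\leq l<h(x)}A_l(x)^2\,r\bigl(\kappa^\circ(a_l(x),a_l(x))-1\bigr),\]
which is within $2\delta/(1-r)$ of $\Phi(x,x)=1$. The Schur norm of a diagonal kernel is its supremum norm.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
We may assume that the right hand side is finite. It suffices to prove the inequality for finitely generated subgroups, so we assume that $G$ is finitely generated. Take a finite subtree that contains a vertex and its images under the generators. The union $T_0$ of its translates is an invariant subtree with finitely many orbits of vertices and edges. Fix $C>\sup_v\Lambda(G_v,\theta)$ and $C'>\Lambda(K)$, and form $T$ as in section \ref{sect:local}.

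Let $E\subset G$ be finite and $0<\varepsilon<1$. Choose a finitely supported $\psi$ on $K$ with $\hsnorm\psi<C'$ that equals $1$ on $\theta(E)$. Let $F$ be a finite symmetric set that contains $1$ and the support of $\psi$. Choose $\rho$ by lemma \ref{lem:radial}, and $r<1$, such that $\rho(d(1,y))\geq1-\varepsilon$ and $r^{d(1,y)}\geq1-\varepsilon$ for all $y\in E$. Let $Y$ be the union of the orbits of the pairs of states that occur in (\ref{eq:Phi}) for $x=1$ and $y\in E$. These pairs are admissible. None of these choices depends on $\delta$.

Now apply proposition \ref{prop:local} with a small $\delta$. Since $\Phi$ is invariant, the formula
\[\varphi(x^{-1}y)=\psi(\theta(x^{-1}y))\,\rho(d(x,y))\,\Phi(x,y)\]
defines a function $\varphi$ on $G$. It has finite support by lemma \ref{lem:finite}, and $(1-\varepsilon)^2\leq\varphi\leq1$ on $E$. If we replace $\Phi$ by $\Phi_0$ on the right hand side, we get a kernel of Schur norm at most $(1+\varepsilon)CC'$, by lemma \ref{lem:norm}. The difference between the two kernels is
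\[\psi(1)\rho(0)\,[x=y]\,(\Phi-\Phi_0)+\sum_{i,j\geq1}\sum_{f\in F}\psi(f)\rho(i+j)\,1_{\cD_{i,j,f}}\,(\Phi-\Phi_0).\]
This is a finite sum whose coefficients do not depend on $\delta$. By lemma \ref{lem:compare}, its Schur norm is at most $\varepsilon$ when $\delta$ is small enough. Then $\hsnorm\varphi\leq(1+\varepsilon)CC'+\varepsilon$. As $E$ and $\varepsilon$ were arbitrary, $\Lambda(G)\leq CC'$.
\end{proof}

\section{Amalgamated free products and their von Neumann algebras}\label{sect:cons}
We apply theorem \ref{thm:main} to Bass--Serre trees \cite{S}. Recall that $\Lg(G_1\ast_HG_2)=\Lg G_1\ast_{\Lg H}\Lg G_2$, so each statement is also a statement about the W$^\ast$CBAP constant of an amalgamated free product von Neumann algebra. A \emph{completion} of $G_1\supset H\subset G_2$ is a group $K$ with embeddings of $G_1$ and $G_2$ that agree on $H$.

\begin{theorem}\label{thm:amalgam}
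Let $G=G_1\ast_HG_2$ and put $\lambda=\max(\Lambda(G_1),\Lambda(G_2))$.
\begin{enumerate}
\item The group $G$ is weakly amenable if and only if $\lambda<\infty$ and there are homomorphisms from $G_1$ and $G_2$ to a weakly amenable group that agree on $H$ and are injective on $H$.
\item The constant $\Lambda(G)$ is the minimum of $\Lambda(K)$ over all completions $K$.
\item If $H$ is a retract of both $G_1$ and $G_2$, then $\lambda\leq\Lambda(G)\leq\Lambda(H)\lambda$.
\item If $H$ is finite, or if $H$ embeds into both $H_1(G_1;\IQ)$ and $H_1(G_2;\IQ)$ under the natural maps, then $\Lambda(G)=\lambda$.
\end{enumerate}
Moreover, for every group $K$ and every subgroup $H\subset K$,
\begin{equation}\label{eq:double}
\Lambda(K\ast_HK)=\Lambda\bigl(\langle K,t\mid tht^{-1}=h\ (h\in H)\rangle\bigr)=\Lambda(K).
\end{equation}
\end{theorem}
\begin{proof}
The lower bounds in (3), (4) and (\ref{eq:double}) hold because $\Lambda$ is monotone under inclusion. The necessity in (1), and the fact that the minimum in (2) is at most $\Lambda(G)$, hold because $G$ is itself a completion. Everything else is theorem \ref{thm:main} for a suitable $\theta$.

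In (1) and (2) we use the homomorphism induced on $G$. In (2) it is injective on the vertex groups, so $\Lambda(G_v,\theta)=1$. In (3) we use the retraction onto $H$. In (4) we use the trivial homomorphism, respectively the homomorphism to the pushout of the vector spaces $H_1(G_i;\IQ)$ over their common subspace $H\otimes\IQ$. In (\ref{eq:double}) we use the obvious retractions onto $K$, which are injective on the vertex groups.
\end{proof}

Here is an example in which $\theta$ is injective on the edge groups but not on all vertex groups. In characteristic $0$ the full group of polynomial automorphisms of the plane contains $\IZ^2\rtimes\SL_2(\IZ)$, so it is not weakly amenable.

\begin{corollary}
For every field $k$, the group $G$ of polynomial automorphisms of the affine plane over $k$ that fix the origin satisfies $\Lambda(G)=1$.
\end{corollary}
\begin{proof}
By the theorem of Jung and van der Kulk \cite{vdK}, the full automorphism group is the amalgamated free product of the affine group and the solvable group of triangular automorphisms, over their intersection. Let $G$ act on the Bass--Serre tree, and let $\theta:G\to\GL_2(k)$ be the differential at the origin. An affine map with a fixed point and trivial linear part is the identity. So $\theta$ is injective on the intersection of $G$ with any conjugate of the affine group, and in particular on the edge stabilizers. The other vertex stabilizers are solvable. Finally, $\Lambda(\GL_2(k))=1$ by \cite{KL}.
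\end{proof}

The radial multipliers of \cite{D} exist on every tracial amalgamated free product. One may therefore ask whether (\ref{eq:double}) holds for all tracial von Neumann algebras. It does not.

\begin{proposition}
There are a tracial von Neumann algebra $M$ of type $\mathrm I_3$ and an abelian subalgebra $P\subset M$ such that $M\ast_PM$ does not have the W$^\ast$CBAP.
\end{proposition}
\begin{proof}
Let $\sigma_1,\sigma_2$ freely generate a subgroup $\FG_2$ of finite index in $\SL_2(\IZ)$, and let $\sigma_0$ be the identity. The action of $\FG_2$ on $A=\Lg\IZ^2$ is free. Let $M=\mathrm M_3(A)$ with matrix units $(e_{ij})_{0\leq i,j\leq2}$, and let $P=\{\sum_i\sigma_i(a)e_{ii}\mid a\in A\}$. Put $\widetilde M=M\ast_PM$, and denote by $q$ the projection $e_{00}$ in the second copy of $M$.

The projections $e_{ii}$ and $q$ commute with $P$, and their conditional expectations onto $P$ are the scalar $1/3$. So $e_{ii}$ and $q$ are free projections of the same trace, and $e_{ii}\wedge(1-q)=q\wedge(1-e_{ii})=0$. The polar decomposition of $qe_{ii}$ shows that they are equivalent in $P'\cap\widetilde M$. Choose $w_i\in P'\cap\widetilde M$ with $w_i^\ast w_i=e_{00}$ and $w_iw_i^\ast=e_{ii}$. For $i=1,2$, the element $u_i=e_{0i}w_i$ is a unitary in $e_{00}\widetilde Me_{00}$, and $u_i(ae_{00})u_i^\ast=\sigma_i(a)e_{00}$ for $a\in A$.

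Since the action is free, the conditional expectation onto $Ae_{00}$ vanishes on every nontrivial reduced word in $u_1,u_2$. Hence $e_{00}\widetilde Me_{00}$ contains $A\rtimes\FG_2=\Lg(\IZ^2\rtimes\FG_2)$, which does not have the W$^\ast$CBAP \cite{H86,O}. That property passes to corners and to subalgebras of tracial von Neumann algebras, so $\widetilde M$ does not have it either.
\end{proof}

\section{Embeddings into finitely presented groups}\label{sect:higman}

\begin{theorem}[see theorem \ref{thm:higman:intro}]\label{thm:higman}
Let $Q$ be a group with a countable set of generators and a recursively enumerable set of relations. Then $Q$ embeds into a finitely presented group $G$ with $\Lambda(G)=\Lambda(Q)$.
\end{theorem}

The outline of the proof is classical. Benign subgroups and the final HNN extension are due to Higman \cite{Hi}, and the use of Diophantine equations is due to Valiev, see \cite[Section IV.7]{LS}. What we have to arrange is that every splitting in the argument satisfies the hypothesis of theorem \ref{thm:main}.

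Let $\cW$ be the class of finitely presented groups with $\Lambda=1$. It contains the finitely presented amenable groups and is closed under finite direct products. By (\ref{eq:double}), if $K\in\cW$ and $L\subset K$ is finitely generated, then $\langle K,t\mid[t,L]=1\rangle\in\cW$. In particular $\cW$ contains the free groups of finite rank. We call a finitely generated group \emph{tame} if it embeds into a group in $\cW$. If $\Gamma$ and $\Gamma'$ are tame, then so are $\Gamma\times\Gamma'$ and $\Gamma\ast\IZ$.

\begin{definition}
A subgroup $H$ of a tame group $\Gamma$ is \emph{$\cW$-benign} if $H=\pi^{-1}(L)$ for a homomorphism $\pi:\Gamma\to K$ with $K\in\cW$ and a finitely generated subgroup $L\subset K$.
\end{definition}

We can always take $\pi$ injective: if $\Gamma\subset K'\in\cW$, replace $K$ by $K\times K'$ and $L$ by $L\times K'$.

\begin{lemma}\label{lem:benign}
Finitely generated subgroups of tame groups are $\cW$-benign. The intersection of two $\cW$-benign subgroups, and the subgroup that they generate, are $\cW$-benign. So are images and preimages of $\cW$-benign subgroups under homomorphisms between tame groups.
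\end{lemma}
\begin{proof}
The statements about finitely generated subgroups and preimages are clear. Let $H_1,H_2\subset\Gamma$ be $\cW$-benign. Using a direct product, we find $\Gamma\subset K\in\cW$ and finitely generated $L_1,L_2\subset K$ with $H_i=\Gamma\cap L_i$. Then $H_1\cap H_2$ is the preimage of $L_1\times L_2$ under the diagonal embedding into $K\times K$.

Let $J=\langle H_1,H_2\rangle$. The group $\langle K,t_1,t_2\mid[t_1,L_1]=[t_2,L_2]=1\rangle$ belongs to $\cW$. Its subgroup $L=\langle t_1\Gamma t_1^{-1},t_2\Gamma t_2^{-1}\rangle$ is finitely generated and contains $J$. Write an element of $L$ as
\[z_0\,(t_{i_1}g_1t_{i_1}^{-1})\,z_1\cdots(t_{i_m}g_mt_{i_m}^{-1})\,z_m\qquad(z_s\in J,\ g_s\in\Gamma)\]
with $m$ minimal. Then $g_s\notin H_{i_s}$, and $z_s\notin H_{i_s}$ whenever $i_s=i_{s+1}$. By Britton's lemma, the element lies in $K$ only if $m=0$. So $\Gamma\cap L=J$.

Finally, let $H\subset\Gamma$ be $\cW$-benign and let $\pi:\Gamma\to\Gamma'$ be a homomorphism. The graph of $\pi$ is finitely generated, so its intersection with $H\times\Gamma'$ is $\cW$-benign in $\Gamma\times\Gamma'$. Together with $\Gamma\times\{1\}$, this intersection generates $\Gamma\times\pi(H)$. The preimage of that group in the second factor is $\pi(H)$.
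\end{proof}

Let $\Gamma$ be tame. For a subset $S\subset\Gamma$, put $H_S=\langle sts^{-1}\mid s\in S\rangle\subset\Gamma\ast\langle t\rangle$. We call $S$ \emph{good} if $H_S$ is $\cW$-benign.

\begin{lemma}\label{lem:good}
Singletons and finitely generated subgroups are good. Consider a finite system of conditions on variables that range over tame groups, each of the form
\[x\in S\ \text{ with $S$ good},\qquad y=\pi(x)\ \text{ with $\pi$ a homomorphism},\qquad\text{or}\qquad z=xy.\]
Then the projection of the set of solutions onto any subset of the variables is good.
\end{lemma}
\begin{proof}
Singletons are good by lemma \ref{lem:benign}. The group $H_\Gamma$ is the kernel of $\Gamma\ast\langle t\rangle\to\Gamma$, so it is $\cW$-benign, and it is free on the elements $sts^{-1}$. Hence $H_{S\cap S'}=H_S\cap H_{S'}$, and intersections of two good sets are good. A homomorphism $\pi:\Gamma\to\Gamma'$, extended by $t\mapsto t$, maps $H_S$ onto $H_{\pi(S)}$. So images of good sets are good.

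If $L\subset\Gamma$ is a finitely generated subgroup, then $L$ normalizes $H_{LS}$, and therefore $H_{LS}=\langle L,H_S\rangle\cap H_\Gamma$. So $LS$ is good when $S$ is good. In particular $L$ is good, and so is the graph of a homomorphism. The set $\{(x,y,xy)\}\subset\Gamma^3$ is good because it is the product of the subgroups $\{(x,1,x)\}$ and $\{(1,y,y)\}$.

If $S\subset\Gamma'$ is good, then so is $\Gamma\times S=(\Gamma\times\{1\})(\{1\}\times S)$. Intersecting with the graph of $\pi$ and projecting, we see that $\pi^{-1}(S)$ is good. The set of solutions of a system is a finite intersection of preimages of good sets, so it is good, and so are its projections.
\end{proof}

\begin{lemma}\label{lem:numbers}
Every recursively enumerable subset of $\IN$ is a good subset of $\IZ$.
\end{lemma}
\begin{proof}
The integer Heisenberg group $\langle X,Y\rangle$ is tame, and $[X^m,Y^n]=[X,Y]^l$ holds if and only if $l=mn$. By lemma \ref{lem:good}, the graph of multiplication is good in $\IZ^3$. By Matiyasevich's theorem \cite{Ma}, every recursively enumerable subset of $\IN$ is a projection of the set of integer zeros of a polynomial with integer coefficients. Now apply lemma \ref{lem:good} again.
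\end{proof}

\begin{proposition}\label{prop:benign}
Let $\FG$ be a free group of finite rank. Every recursively enumerable subgroup $N\subset\FG$ is $\cW$-benign.
\end{proposition}
\begin{proof}
We may assume that $\FG$ is nontrivial. Let $\lambda_1,\ldots,\lambda_{q-1}$ be the free generators and their inverses, and let $\lambda_0=1$. Define a computable surjection $\dec:\IN\to\FG$ by
\[\dec(0)=1,\qquad\dec(qy+i)=\lambda_i\dec(y)\quad(y\in\IN,\ 0\leq i<q).\]
Consider the multiple HNN extension
\[\Gamma=\langle a,\tau_0,\ldots,\tau_{q-1}\mid\tau_ia\tau_i^{-1}=a^q\ (0\leq i<q)\rangle.\]
Identifying all $\tau_i$ gives a homomorphism onto a solvable Baumslag--Solitar group that is injective on $\langle a\rangle$. So $\Gamma\in\cW$, by theorem \ref{thm:main}. On the free group $\FG_q$ with basis $u_0,\ldots,u_{q-1}$, define homomorphisms $\pi:\FG_q\to\FG$ and $\pi_1,\pi_2:\FG_q\to\Gamma$ by
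\[\pi(u_i)=\lambda_i,\qquad\pi_1(u_i)=\tau_i,\qquad\pi_2(u_i)=a^i\tau_i.\]
Say that $w\in\FG_q$ \emph{has value} $y\in\IZ$ if $\pi_2(w)=a^y\pi_1(w)$. An element has at most one value. If $w$ has value $y$, then $u_iw$ has value $qy+i$. So every $y\in\IN$ is the value of some $w$.

\textbf{step 1:} If $w$ has value $y$, then $y\geq0$ and $\pi(w)=\dec(y)$.

We use induction on the length of $w$. The case $w=1$ is clear. Let $w=u_i^{\pm1}w'$ be reduced, and let $v$ be the vertex $\langle a\rangle$ of the Bass--Serre tree of $\Gamma$. For $s=1,2$, the vertices $\pi_s(w'')^{-1}v$, where $w''$ runs through the terminal segments of $w$, form a path from $v$. This path is a geodesic, because killing $a$ maps it to a geodesic of the same length in the Cayley tree of $\FG_q$. Since $w$ has a value, the two geodesics have the same endpoint. So they coincide, and in particular $w'$ has a value $y'$. By induction, $y'\geq0$ and $\pi(w')=\dec(y')$. If $w=u_iw'$, then $y=qy'+i$. If $w=u_i^{-1}w'$, then $y'=qy+i$, which forces $y\geq0$. In both cases the claim follows from the definition of $\dec$.

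\textbf{step 2:} The set $N$ is good.

The set $S=\dec^{-1}(N)$ is good by lemma \ref{lem:numbers}. By step 1,
\[N=\{g\in\FG\mid\text{there are }w\in\FG_q\text{ and }y\in S\text{ with }g=\pi(w)\text{ and }\pi_2(w)=a^y\pi_1(w)\}.\]
So $N$ is good by lemma \ref{lem:good}.

\textbf{step 3:} The subgroup $N$ is $\cW$-benign.

Let $c$ be the flip of $\FG\times\FG$, so that $(\FG\times\FG)\rtimes\langle c\rangle\in\cW$. Map $\FG\ast\langle t\rangle$ to this group by $g\mapsto(g,1)$ and $t\mapsto c$. The image of $H_N$ is generated by the elements $(s,s^{-1})c$ with $s\in N$. Its intersection with $\FG\times\FG$ is contained in $N\times N$ and contains all $(s,s^{-1})$ with $s\in N$. So this intersection projects onto $N$ in the first coordinate, and lemma \ref{lem:benign} applies.
\end{proof}

\begin{lemma}\label{lem:rope}
Let $K$ be a group with $\Lambda(K)=1$, let $D\subset K$ be a subgroup, and let $\pi:D\to Q$ be a homomorphism. Then the HNN extension
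\[G=\langle K\times Q,\,s\mid s(d,1)s^{-1}=(d,\pi(d))\ (d\in D)\rangle\]
contains $Q$ and satisfies $\Lambda(G)=\Lambda(Q)$.
\end{lemma}
\begin{proof}
Both associated subgroups are isomorphic to $D$ by projection onto the first coordinate, so $G$ is an HNN extension and contains $K\times Q$. The homomorphism $\theta:G\to K$ that kills $Q$ and $s$ is injective on the edge groups. Theorem \ref{thm:main} and (\ref{eq:product}) give $\Lambda(G)\leq\Lambda(Q)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:higman}]
We first reduce to the finitely generated case. Let $y_1,y_2,\ldots$ be the generators of $Q$. Let $K$ be free on $b,c$, let $D$ be freely generated by the elements $d_i=b^icb^{-i}$, and put $\pi(d_i)=y_i$. In the group of lemma \ref{lem:rope} we have $y_i=d_i^{-1}sd_is^{-1}$. So this group is generated by $b,c,s$ and is recursively presented. It contains $Q$ and has the same constant.

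We may therefore assume that $Q=\FG/N$, where $\FG$ is free of finite rank and $N$ is recursively enumerable. By proposition \ref{prop:benign}, there are $\FG\subset K_0\in\cW$ and a finitely generated $L\subset K_0$ with $\FG\cap L=N$. Let
\[K=\langle K_0,t\mid[t,L]=1\rangle\in\cW,\qquad D=\langle\FG,t\FG t^{-1}\rangle.\]
By Britton's lemma, $D=\FG\ast_Nt\FG t^{-1}$. So there is a homomorphism $\pi:D\to Q$ that is the quotient map on $\FG$ and is trivial on $t\FG t^{-1}$. The corresponding group $G$ of lemma \ref{lem:rope} contains $Q$ and satisfies $\Lambda(G)=\Lambda(Q)$.

It remains to see that $G$ is finitely presented. Take the relations of $K$, the relations saying that the generators of $K$ commute with those of $Q$, and the relations for $s$ on the finitely many generators of $D$. For a word $w\in N$, let $\bar w$ be the same word in the generators of $Q$. In $K$ we have $w=twt^{-1}$, so these finitely many relations imply that
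\[w\bar w=sws^{-1}=s\,twt^{-1}s^{-1}=twt^{-1}=w.\]
Thus they imply all relations $\bar w=1$ of $Q$, and they form a presentation of $G$.
\end{proof}

The last sentence of theorem \ref{thm:higman:intro} follows, because weak amenability passes to subgroups and finitely generated subgroups of finitely presented groups are recursively presented.

\end{document}
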